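\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\usepackage[paper=a4paper,margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Qbar}{\overline{\mathbf{Q}}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\e}{\varepsilon}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\NS}{\mathrm{NS}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}--}

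\begin{document}

\title[Uniform bounds for finite orbits]{Uniform bounds for finite orbits of automorphism groups of projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a non-elementary group of automorphisms of a complex projective surface, and assume that it is not a Kummer group. We prove that the number of periodic points of $\Gamma$ outside its maximal invariant curve is bounded in terms of the degrees of the generators alone. Neither parabolic elements nor a number field of definition are required. This follows from a uniform bound for the degree of a curve containing the common periodic points of two loxodromic automorphisms.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Setting}
Let $X$ be a smooth complex projective surface. An automorphism $f$ of $X$ is \textbf{loxodromic} if the spectral radius $\lambda_f$ of $f^*$ on $H^2(X;\Z)$ exceeds $1$. A group $\Gamma\subset\Aut(X)$ is \textbf{non-elementary} if its image $\Gamma^*$ in $\GL(H^2(X;\R))$ contains a non-abelian free group. Such a group has a largest invariant curve $D_\Gamma$, possibly empty. We are interested in its \textbf{periodic points}, that is, in the points with a finite orbit.

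Torsion points of abelian surfaces provide groups with many periodic points. One calls $(X,\Gamma)$ a \textbf{Kummer group} if there are an abelian surface $A$, a finite group $G\subset\Aut(A)$ and a birational morphism $X\to A/G$ through which $\Gamma$ is induced by automorphisms of $A$ normalizing $G$. The main theorem of Cantat and Dujardin \cite[Theorem B]{CD} says that a non-elementary group with Zariski dense periodic points is a Kummer group, provided that it is defined over a number field and contains a parabolic element. In \cite[\S 6.3]{CD} they ask whether these two hypotheses are needed, and whether the size of finite invariant sets can be bounded in terms of the data.

\subsection{Main results}
Fix a very ample divisor $H$ on $X$. The \textbf{degree} of a curve $C$ is $H\cdot C$, and that of an automorphism $f$ is $H\cdot f^*H$.

\begin{mthm}\label{A}
For every $d\geq1$ there is an integer $N(d)$ with the following property. Let $X$ be a smooth complex projective surface with a very ample divisor, and let $\Gamma\subset\Aut(X)$ be a non-elementary group generated by automorphisms of degree at most $d$. If $(X,\Gamma)$ is not a Kummer group, then $\Gamma$ has at most $N(d)$ periodic points outside $D_\Gamma$.
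\end{mthm}

Thus both hypotheses are removed, and non-density is replaced by a bound which does not depend on the surface. The remaining restrictions are necessary. A Kummer group with one finite orbit has a dense set of them \cite[\S4.3]{CD}, the curve $D_\Gamma$ may be fixed pointwise \cite{Blanc}, and the examples of \cite[\S2.5]{CD} show that $N(d)$ must grow with $d$.

We deduce Theorem~\ref{A} from a statement in which no finite orbit is assumed to exist.

\begin{mthm}\label{B}
For every $d\geq1$ there is an integer $N'(d)$ such that, for all loxodromic automorphisms $f$ and $g$ of degree at most $d$ of a smooth complex projective surface $X$, one of the following holds:
\begin{enumerate}[\rm(1)]
\item $f^m=g^n$ for some non-zero integers $m$ and $n$;
\item $(X,\langle f,g\rangle)$ is a Kummer group;
\item the common periodic points of $f$ and $g$ lie on a curve of degree at most $N'(d)$.
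\end{enumerate}
\end{mthm}

This is a uniform answer to Kawaguchi's question, as reformulated in \cite[\S6.3]{CD}. We also obtain a relative form of the theorem of Cantat and Dujardin.

\begin{mcor}\label{Cor}
Let $\X\to S$ be a smooth projective family of surfaces over an irreducible complex variety, with a fiberwise non-elementary action of a finitely generated group $\Gamma$. If the periodic points of $\Gamma$ are Zariski dense in the total space $\X$, then the general fiber is a Kummer group.
\end{mcor}

For translations along two elliptic or abelian fibrations, non-density of finite orbits was proved in \cite{CTZ,DT} by methods related to the relative Manin--Mumford problem; such fibrations need not exist here. The uniformity question for Wehler surfaces appears in \cite{FLST}. Roda \cite{Roda} classifies hyperbolic stationary measures without using parabolic elements, but we shall not need any classification of measures. Theorem~\ref{B} is the analogue of the conjecture of DeMarco, Krieger and Ye \cite{DKY} on rational maps of $\P^1$, recently settled in \cite{DM} (see also \cite{GY,JY}). For polynomial automorphisms of the plane, see \cite{DF} for finiteness results and \cite{AZ} for uniform bounds in one-parameter families.

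\subsection{Proof strategy}
We follow the scheme of \cite{DGH,YZ2}, brought to dynamics in \cite{MS}: a non-degeneracy property of a family implies that parameters with many periodic points have bounded height. The arithmetic Hodge index theorem, whose use in dynamics goes back to \cite{YZ1}, then gives a fiber on which the invariant currents satisfy the same linear relations as their cohomology classes. This is an archimedean counterpart of the canonical vector heights of Baragar studied in \cite[\S8]{CD}. Laminarity and the theorem of Cantat and Dupont \cite{CDp} show that such a fiber is a Kummer group.

The main difficulty is non-degeneracy, which we derive from the existence of one isolated fixed point in a fibered power of the family (Theorem~\ref{thm:anchor}). At saddle points we adapt the rescaling argument of Buff and Epstein \cite{BE}. However, the fixed point may be neutral for every element of the group. We then show that some multiplier varies, so that two periodic points collide along a hypersurface of parameters, and this collision allows an induction on the dimension.

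\subsection{Organization of the paper}
Section~\ref{sec:prelim} contains preliminaries, and Section~\ref{sec:currents} the criterion for Kummer groups. Canonical classes in families are set up in Section~\ref{sec:classes}. Non-degeneracy is proved in Section~\ref{sec:nondeg} and Theorem~\ref{B} in Section~\ref{sec:heights}. Theorem~\ref{A} and Corollary~\ref{Cor} are deduced in Section~\ref{sec:end}, where we also list what remains open.

\section{Periodic curves and Kummer groups}\label{sec:prelim}

\subsection{Preliminaries}\label{par:prelim}
We refer to \cite{Cantat} and \cite[\S3]{CD} for the following facts. Let $f$ be loxodromic. There is a nef isotropic class $\theta_f\in\NS(X;\R)$, unique up to a positive factor, such that $f^*\theta_f=\lambda_f\theta_f$. On the orthogonal complement of $\theta_f$ and $\theta_{f^{-1}}$ the powers of $f^*$ are bounded. The class $\theta_f$ contains a unique closed positive current $T_f$, which has continuous potentials. The measure of maximal entropy $\mu_f$ is ergodic and proportional to $T_f\wedge T_{f^{-1}}$, and saddle periodic points are Zariski dense.

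The class $u_f=\theta_f+\theta_{f^{-1}}$ is nef and big. The periodic curves of $f$ are the curves orthogonal to it, and we denote their union by $D_f$. As for every nef and big class on a surface, there is an effective $\R$-divisor $E_f$ supported on these curves such that $u_f-E_f$ is ample.

If the irregularity $q(X)$ is positive, then $X$ is a blow-up of an abelian surface and every subgroup of $\Aut(X)$ is a Kummer group. If $q(X)=0$, then $\Aut(X)$ acts on $H^2(X;\R)$ with finite kernel. In that case, two loxodromic elements $f,g$ either satisfy a relation $f^m=g^n$ with $mn\neq0$, or generate a non-elementary group; the four lines $\R\theta_{f^{\pm1}}$, $\R\theta_{g^{\pm1}}$ are then distinct.

If $\Gamma$ is non-elementary, the classes $\theta_f$ of its loxodromic elements span an irreducible representation $\Pi_\Gamma$, and $D_\Gamma$ is the union of the curves orthogonal to $\Pi_\Gamma$. Neither changes when $\Gamma$ is replaced by a finite index subgroup. We call $f\in\Gamma$ \textbf{good} if it is loxodromic and $D_f=D_\Gamma$. Good elements exist by \cite[Theorem D]{CD}. If $f$ is good and $u\in\Pi_\Gamma$ is close to $u_f$, then $u-E_f$ is ample; so $u$ is nef, and is orthogonal only to the curves in $D_\Gamma$.

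\begin{lem}\label{lem:good}
Every non-elementary normal subgroup of $\Gamma$ contains a good element. If $\Gamma^*$ is torsion free, $h$ is good and $\gamma\in\Gamma$, then $h^n\gamma h^n$ is good for large $n$.
\end{lem}

\begin{proof}
If $\Gamma_1$ is normal and non-elementary, $D_{\Gamma_1}$ is $\Gamma$-invariant, hence equal to $D_\Gamma$. This gives the first assertion. If $\gamma^*$ mapped $\R\theta_h$ to $\R\theta_{h^{-1}}$, it would exchange these two lines, by discreteness of $\Gamma^*$, and would have finite order. Since this is excluded,
\begin{equation}\label{eq:pingpong}
\lambda_h^{-2n}\big((h^n\gamma h^n)^{\pm1}\big)^*\longrightarrow c_\pm\, p_\pm,\qquad c_\pm>0,
\end{equation}
where $p_\pm$ is the spectral projector of $h^*$ onto $\R\theta_{h^{\pm1}}$. So $h^n\gamma h^n$ is loxodromic, and its eigenlines converge to those of $h$.
\end{proof}

\begin{lem}\label{lem:entire}
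Let $T$ be a closed positive current with continuous potentials, and $E$ an effective $\R$-divisor such that the class of $T-E$ is ample. If $\xi\colon\C\to X$ is a non-constant entire curve not contained in $E$, then $\xi^*T\neq0$.
\end{lem}

\begin{proof}
Write $T=\omega+[E]-dd^c\psi$, where $\omega$ is K\"ahler and $\psi$ is bounded from above and finite off $E$. If $\xi^*T=0$, then $dd^c(\psi\circ\xi)\geq\xi^*\omega$, contradicting Liouville's theorem.
\end{proof}

\subsection{A topological characterization}
In \cite{CDp}, a loxodromic automorphism is called a \emph{Kummer example} if, after an equivariant birational contraction onto an orbifold, it lifts to a finite orbifold cover by a torus.

\begin{lem}\label{lem:top}
A non-elementary group $\Gamma$ is a Kummer group if and only if $\pi_1(X\setminus D_\Gamma)$ is virtually $\Z^4$. This holds as soon as one good element is a Kummer example.
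\end{lem}

\begin{proof}
Suppose that $\Gamma$, or a good element, comes from a diagram $X\to X_0\leftarrow A$ with $A$ a torus. Loxodromic automorphisms of $A$ have no periodic curve. Hence $X\to X_0$ contracts exactly $D_\Gamma$, and $A\to X_0$ is \'etale outside a finite set. So $\pi_1(X\setminus D_\Gamma)$ is virtually $\Z^4$.

Conversely, a characteristic finite index subgroup isomorphic to $\Z^4$ defines a normal Galois cover $X'\to X$, with group $G$, to which all elements of $\Gamma$ lift. Let $X''$ be the minimal resolution of $X'$. The curves of $X''$ above $D_\Gamma$ are periodic under a loxodromic automorphism, so their classes are linearly independent. Removing them does not change the first Betti number, which is therefore $4$. Thus $X''$ is a blow-up of an abelian surface $A$. The morphism $X''\to A$ contracts all periodic curves, so it factors through $X'$ and induces the required morphism $X=X'/G\to A/G$.
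\end{proof}

\subsection{Families}\label{par:families}
A \textbf{family} is a smooth projective morphism $\pi\colon\X\to S$ onto an irreducible quasi-projective variety, whose fibers $X_s$ are connected surfaces with $q=0$, together with a finitely generated group $\Gamma$ of $S$-automorphisms which is non-elementary on the fibers. We always write $b=\dim S$. The family is \textbf{prepared} if:
\begin{enumerate}[(P1)]
\item there are morphisms from $\X$ to projective spaces, each embedding every fiber, such that the pull-backs $A_1,\dots,A_\rho$ of $\cO(1)$ form a basis of a $\Gamma$-invariant subspace $V\subset\mathrm{Pic}(\X)\otimes\R$ which injects into every $\NS(X_s;\R)$;
\item the curves $D_\Gamma\subset X_s$ are the fibers of a relative divisor $\cD_\Gamma$, whose components have irreducible fibers and have their classes in $V$.
\end{enumerate}
Then $V$ contains $\Pi_\Gamma$, and both properties are stable under base change.

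Every family becomes prepared after an \'etale base change from a smooth affine variety. Indeed, spread out a basis of the N\'eron--Severi space of the geometric generic fiber, and the divisor $E_f$ of a loxodromic element $f$. Since ampleness is an open condition, (P2) then holds for the curves $D_f$, with a divisor $\cD_f$. It follows for every non-elementary subgroup containing a power of $f$, whose invariant curve is selected among the components of $D_f$ by a cohomological condition. After a further shrinking, $\X\setminus\cD_\Gamma\to S$ is topologically locally trivial. By Lemma~\ref{lem:top}, \emph{either all fibers are then Kummer groups, or none is.}

\section{Linear relations between invariant currents}\label{sec:currents}

\begin{thm}\label{thm:criterion}
Let $\Gamma\subset\Aut(X)$ be non-elementary. Suppose that some currents $T_f$, with $f\in\Gamma$ loxodromic, span a non-zero $\Gamma$-invariant vector space $\mathcal T$ which injects into $H^2(X;\R)$. Then $(X,\Gamma)$ is a Kummer group.
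\end{thm}

We use the following description of $T_f$, which originates in \cite{BLS} (see \cite[\S\S5, 7, 8]{Cantat} and \cite{CDp} for projective surfaces). In a suitable bidisk there is a uniformly laminar current
\[
S_f=\int[\Delta_a]\,d\nu(a)\leq T_f,\qquad S_f\wedge T_{f^{-1}}\neq0.
\]
The $\Delta_a$ are disjoint graphs contained in stable manifolds. These manifolds are injectively immersed copies of $\C$, on which $T_f$ pulls back to $0$. For a suitable cut-off function $0\leq\chi\leq1$, the currents $\lambda_f^{-n}f^{n*}(\chi S_f)$ converge to $cT_f$ with $c>0$.

Each of the latter currents is dominated by the part of $T_f$ which is absolutely continuous with respect to $\sum_nf^{n*}S_f$. Hence so is $cT_f$, and
\begin{equation}\label{eq:ac}
T_f\ll\sum_{n\geq0}f^{n*}S_f.
\end{equation}
We call the disks $f^{-n}(\Delta_a)$ the \emph{stable disks} of $f$.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
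By irreducibility, $\mathcal T$ maps isomorphically onto $\Pi_\Gamma$. It contains $T_h$ for every loxodromic $h\in\Gamma$, since $T_h$ is a multiple of $\lim\lambda_h^{-n}h^{n*}T_f$ for some $T_f\in\mathcal T$.

\step1 \emph{If $\R\theta_f\neq\R\theta_g$, then outside an algebraic curve the stable disks of $f$ and of $g$ have no open piece in common.}

Let $\xi,\xi'\colon\C\to X$ parametrize stable manifolds of $f$ and $g$ with a common piece. The analytic set $\{\xi(z)=\xi'(z')\}\subset\C^2$ contains a closed irreducible curve. It is the graph of a holomorphic function on a domain $\Omega\subset\C$, which tends to infinity at the finite boundary points. By Rad\'o's theorem, $\C\setminus\Omega$ is discrete. Hence $\xi^*(T_f+T_g)=0$. Since $\theta_f+\theta_g$ is nef and big, Lemma~\ref{lem:entire} confines $\xi$ to a curve depending only on $f$ and $g$. Our currents give no mass to curves, so we may discard such disks.

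\step2 \emph{Each $T_f$ is absolutely continuous.}

We can write $T_f=\sum c_iT_{g_i}$ with $\R\theta_{g_i}\neq\R\theta_f$, so that
\begin{equation}\label{eq:dom}
T_f\leq\sum|c_i|\,T_{g_i}.
\end{equation}
By Step 1 and \cite[Lemma 6.4]{BLS}, a stable disk of $g_i$ is tangent to the $\Delta_a$ at no more than countably many points. By the $\lambda$-lemma, the holonomy of the lamination $(\Delta_a)$ between holomorphic transversals is locally quasiconformal, so it preserves sets of zero area. Let $\Sigma$ be the union of the $\Delta_a$ indexed by a set of zero area carrying the singular part of $\nu$. Then $\Sigma$ has zero area in every stable disk of $g_i$. By \eqref{eq:ac} and \eqref{eq:dom}, $T_f$ gives no mass to $\Sigma$. So $\nu$ is absolutely continuous. The same follows for $S_f$, by quasiconformality and Fubini's theorem, and then for $T_f$, by \eqref{eq:ac}.

\step3 \emph{Conclusion.}

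View the elements of $\mathcal T$ as forms with $L^1$ coefficients. The pointwise product of $T_f$ and $T_g$ is dominated by the measure $T_f\wedge T_g$, by regularization and Fatou's lemma. Integrating pointwise products therefore defines a $\Gamma$-invariant bilinear form on $\Pi_\Gamma$. The endomorphism representing it with respect to the intersection form commutes with $\Gamma$. It has $\theta_f$ as an eigenvector, so it is a scalar $c$.

By \eqref{eq:ac} and \eqref{eq:dom}, some $f^{n*}S_f$ and some $g_i^{m*}S_{g_i}$ have non-zero densities on a common set of positive volume. By Step 2 they are transverse almost everywhere on this set, so $c>0$. Hence, for every loxodromic $h\in\Gamma$, the measure $T_h\wedge T_{h^{-1}}$ has a non-zero absolutely continuous part. By ergodicity $\mu_h$ is absolutely continuous, and by the Main Theorem of \cite{CDp} $h$ is a Kummer example. Choose $h$ good and apply Lemma~\ref{lem:top}.
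\end{proof}

\section{Canonical classes in families}\label{sec:classes}

\subsection{Intersection theory}
Let $U$ be an irreducible quasi-projective variety. A \textbf{model class} is an $\R$-line bundle on a projective compactification of $U$, identified with its pull-backs to higher compactifications. Fix an effective Cartier divisor $\partial$ supported on the whole boundary of one compactification. A \textbf{class} is the limit of a sequence of model classes $N_j=B_j+\Phi_j$, where $B_j$ converges in a fixed finite-dimensional space, and the $\Phi_j$ are boundary divisors with $|\Phi_j-\Phi_l|\leq\e_j\partial$ for $l\geq j$, and $\e_j\to0$. It is \textbf{nef} if the $N_j$ can be chosen nef. Apart from the real coefficients, these are the geometric adelic line bundles of Yuan and Zhang \cite{YZ2}. We use the following properties.
\begin{enumerate}[({I}1)]
\item If $H$ is ample on a compactification and $\e>0$, the stable base locus of $\e H\pm(N_j-N_l)$ is disjoint from $U$ for large $j$ and $l$.
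\item Classes pull back under morphisms. By (I1), intersection numbers of nef classes and model classes can be defined as limits. They satisfy the projection formula and do not change when $U$ is shrunk.
\item In a family, three nef classes on $\X$ have a nef Deligne pairing $\langle N,N',N''\rangle$ on $S$, compatible with base change. On flat models it represents $\pi_*(N\cdot N'\cdot N'')$. It passes to the limit because $|\Phi|\leq\e\pi^*\partial$ implies $|\langle\Phi,N',N''\rangle|\leq\e(N'\cdot N''\cdot X_s)\partial$ (see \cite[Chapter 4]{YZ2}).
\end{enumerate}
We also use Siu's inequality $\vol(A-B)\geq A^n-nA^{n-1}\cdot B$, for nef model classes in dimension $n$ \cite[\S2.2]{Laz}.

\begin{lem}\label{lem:inf}
Let $M$ be a nef class on a smooth variety $U$ of dimension $b$, and $C\subset U$ a prime divisor. Then $(M|_C)^{b-1}$ is the infimum of $M^{b-1}\cdot\overline C$, over all effective Cartier divisors $\overline C$ extending $C$ to a compactification.
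\end{lem}

\begin{proof}
Clearly $(M|_C)^{b-1}\leq M^{b-1}\cdot\overline C$, and we may assume $b\geq2$. Fix $\overline C$ and set $C_k=\overline C-\min(\overline C,k\partial)$, a Cartier divisor on the blow-up of $\overline C\cap k\partial$. Let $M_j$ be nef model classes converging to $M$. For fixed $j$ and large $k$ we have $M_j^{b-1}\cdot C_k=(M_j|_C)^{b-1}$. So it suffices to show that $M_j^{b-1}\cdot C_k$ converges uniformly in $k$.

Let $\Omega$ be a product of $b-2$ of the $M_j$. Since $0\leq C_k\leq\overline C$, we have $|C_k\cdot B\cdot\Omega|\leq c\|B\|$ for $B$ in a fixed finite-dimensional space of model classes, which we take to contain $\partial$. It remains to bound $C_k\cdot\Phi\cdot\Omega$ when $|\Phi|\leq\e\partial$. Replacing $\Phi$ by $\e\partial\pm\Phi$, we only need a lower bound when $0\leq\Phi\leq2\e\partial$. On a smooth model, let $\Phi'$ be the part of $\Phi$ supported in $C_k$. Near $\Phi'$ we have $C_k=\overline C-k\partial$, and $\Phi'\leq(2\e/k)\overline C$. With a fixed ample class $H$, we get
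\[
C_k\cdot\Phi\cdot\Omega\geq(\overline C-k\partial)\cdot\Phi'\cdot\Omega\geq-ck\,H\cdot\Phi'\cdot\Omega\geq-2c\e\,H\cdot\overline C\cdot\Omega.\qedhere
\]
\end{proof}

\subsection{Canonical classes}\label{par:canonical}
Consider a prepared family. For $u\in V$, let $\Theta(u)$ be the corresponding combination of the pull-backs of $\cO(1)$. For $\gamma\in\Gamma$ we have, as in \cite{CS},
\begin{equation}\label{eq:cocycle}
\gamma^*\Theta(u)=\Theta(\gamma^*u)+\phi_{\gamma,u},\qquad|\phi_{\gamma,u}|\leq c_\gamma\|u\|\,\pi^*\beta.
\end{equation}
We read this formula in three ways.
\begin{enumerate}[(a)]
\item $\Theta(u)$ is a model class, $\phi_{\gamma,u}$ is a boundary divisor, and $\beta$ is the boundary divisor of $S$.
\item $\Theta(u)$ carries the Fubini--Study metric, $\phi_{\gamma,u}$ is a smooth function on $\X(\C)$, and $\beta$ is a continuous function on $S(\C)$.
\item The family is defined over a number field, $S$ is closed in an affine space, and $\Theta(u)$ also carries the standard metrics at finite places. Then $\phi_{\gamma,u}$ is a collection of functions indexed by the places $v$, and $\beta_v(s)=\log^+\|s\|_v+c_v$, with $c_v=0$ for almost all $v$.
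\end{enumerate}
Let $f$ be loxodromic, and normalize $\theta_f=\lim\lambda_f^{-n}f^{n*}A_1$ in $V$. The bound in \eqref{eq:cocycle} is $\Gamma$-invariant and the forward orbit of $A_1-\theta_f$ in $V$ is bounded. So, in all three senses,
\[
\lambda_f^{-n}f^{n*}A_1\longrightarrow L_f:=\Theta(\theta_f)+\sum_{i\geq0}\lambda_f^{-i-1}f^{i*}\phi_{f,\theta_f},\qquad f^*L_f=\lambda_fL_f.
\]
The positive multiples of the $L_f$ are the \textbf{canonical classes}. They are nef, and $\Gamma$ permutes them. In reading (b), the curvature $\widehat T_f$ of $L_f$ is a closed positive current on $\X(\C)$ with continuous potentials, which restricts to $T_f$ on each fiber.

We say that the family is \textbf{non-degenerate} if there is a finite sum $L$ of canonical classes such that $\langle L,L,L\rangle^b>0$. This always holds when $b=0$, and it is insensitive to dominant generically finite base changes.

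\section{Isolated fixed points and non-degeneracy}\label{sec:nondeg}

In this section all families are complex and prepared.

\begin{thm}\label{thm:anchor}
Let $x_1,\dots,x_m\in X_s\setminus D_\Gamma$ be fixed by $\Gamma$. Assume that, for every finite index subgroup of $\Gamma$, the point $x=(x_1,\dots,x_m)$ is isolated in its fixed locus in the fibered power $\X^m_S$. Then the family is non-degenerate.
\end{thm}

\subsection{Collisions of periodic sections}\label{par:collisions}
In this paragraph $S$ is normal, $f\in\Gamma$ is good on every fiber, and $A=L_f+L_{f^{-1}}$. We are given a nef class $M$ on $S$. We set $\ell=M^{b-1}$ and assume that
\begin{equation}\label{eq:degenerate}
M^b=0\quad\text{and}\quad\langle L_1,L_2,L_3\rangle\cdot\ell=0\ \text{ for all canonical classes }L_1,L_2,L_3.
\end{equation}

\begin{lem}\label{lem:zero}
Let $P$ be an $f$-periodic section of $\pi$, not contained in $\cD_\Gamma$. Then $P^*N\cdot\ell=0$ for every canonical class $N$.
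\end{lem}

\begin{proof}
Suppose that $P^*N\cdot\ell>0$. Scale $N$ so that the class $u$ of $D=A-N$ on the generic fiber is nef and $u-E_f$ is ample. Then $u$ has a positive Seshadri constant at $P$. Since $P$ is periodic, $P^*A=0$, so $P^*D\cdot\ell<0$.

Approximate $A$ and $N$ by nef rational model classes $A_{(j)}$ and $N_{(j)}$, and set $D_j=A_{(j)}-N_{(j)}$. By (I1) there is a rational class $D'$ on a model $W\to\overline S$ such that $P^*D'\cdot\ell<0$ and $D'-D_j$ has no stable base point in $\X$ for large $j$. Let $H$ be very ample on $\overline S$ and $F=\pi^*H$. Note that $H\cdot\ell>0$, since $P^*N\cdot\ell>0$. Let $\Xi$ be an ample line bundle on $W$ such that the sheaf of $\cO_{\overline S}$-linear derivations of $\cO_W$, twisted by $\Xi$, is globally generated. Choose rational numbers $\e,\delta>0$, with $\delta$ smaller than the Seshadri constant, such that
\[
P^*(D'+\e F+\delta\Xi)\cdot\ell<0.
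\]
Let $M'$ be an ample rational model class close to $M$, and let $B$ be a very general smooth complete intersection curve for a multiple of $M'$. Then $P^*(D'+\e F+\delta\Xi)$ has negative degree on $B$. We now work on the threefolds obtained by base change to $B$.

We claim that, for $k$ sufficiently divisible, every section of $k(D_j+\e F)$ vanishes along $P$ to order at least $\delta k$. After multiplication by a section of $k(D'-D_j)$ which does not vanish along $P$, it becomes a section of $k(D'+\e F)$ on the normalization of $W_B$. Derivations extend to the normalization \cite{Sei}. If the order is exactly $i$, applying $i$ suitable twisted derivations and restricting to $P$ gives a non-zero section of $P^*(kD'+k\e F+i\Xi)$ on $B$. Hence $i\geq\delta k$.

So these sections span, over $\C(B)$, a space of dimension at most $(v_j+o(1))k^2/2$, where $v_j\to u^2-\delta^2$. Vanishing along $k\e(H\cdot B)$ fibers imposes at most that many conditions per fiber, and leaves sections of $kD_j$. Since $\vol(D_j)\leq A_{(j)}^3$, we obtain
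\[
\limsup_j\vol(D_j+\e F)\leq A^3+3\e(H\cdot B)(u^2-\delta^2).
\]
On the other hand $N$ is isotropic on the fibers, so Siu's inequality gives
\[
\liminf_j\vol(D_j+\e F)\geq(A+\e F)^3-3(A+\e F)^2\cdot N=A^3-3A^2\cdot N+3\e(H\cdot B)u^2.
\]
Thus $\e\delta^2H\cdot B\leq\langle A,A,N\rangle\cdot B$. Letting $M'$ tend to $M$, we contradict \eqref{eq:degenerate}.
\end{proof}

\begin{lem}\label{lem:collision}
Let $P\neq Q$ be $f$-periodic sections, not contained in $\cD_\Gamma$, such that $P$ is not $\Gamma$-periodic. If $P=Q$ along a prime divisor $C\subset S$, then $(M|_C)^{b-1}=0$.
\end{lem}

\begin{proof}
Let $Z\subset\X^2_S$ be the closure of the union of the sections $\Sigma_\gamma=(\gamma P,\gamma Q)$. Passing to a finite index subgroup and to an iterate of $f$, we assume $Z$ irreducible. Shrinking $S$ around the generic point of $C$, we assume $S$ and $C$ smooth and $Z$ flat over $S$. The orbit of $P$ is Zariski dense in $\X$, so the relative dimension $e$ of $Z$ is at least $2$. Let $\Delta$ be the diagonal of $\X^2_S$, and $\Delta_C$ its part above $C$.

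\step1 \emph{No component of $Z$ above $C$ lies in $\Delta$.}

Otherwise $e=2$ and $\Delta_C$ is a divisor of $Z$, while $Z\neq\Delta$. Let $R$ be a prime divisor of the normalization of $Z$ above $\Delta_C$; it is invariant under an iterate of $f$. Let $t$ be a local equation of $C$, and $\alpha=\ord_R(\mathcal I_\Delta)/\ord_R(t)$. Take the limits of $t^{-\alpha}(y'-y)$ as $(y,y')\in Z$ tends to $R$. They attach to a general point of $\pi^{-1}(C)$ a finite set of non-zero vectors tangent to the fiber, equivariantly under that iterate. This is impossible at a saddle periodic point, and such points are Zariski dense.

\step2 \emph{If $Z'\to Z$ is a blow-up to which the $\Sigma_\gamma$ lift, $\widetilde A=p_1^*A+p_2^*A$, and $D$ is a model class on $Z'$ with $\widetilde A^e\cdot D\cdot\ell>0$, then $\Sigma_\gamma^*D\cdot\ell\geq0$ for some $\gamma$.}

Set $n=b+e$ and $N=\widetilde A+\tau M$. Since $M^b=0$, the leading term of $N^{n-1}\cdot D$ is $\binom{n-1}{e}\tau^{b-1}\widetilde A^e\cdot D\cdot\ell$. So $N^{n-1}\cdot D>0$ for some $\tau>0$. Write $D$ as a difference of nef classes, and let $N_j$ be nef model classes converging to $N$. By Siu's inequality, there are $\e>0$ and a small ample class $H'$ such that $N_j+\e D-H'$ is big for all large $j$. Fix such a $j$, and choose $\Sigma_\gamma$ outside an effective representative of this class. By (I1), $\Sigma_\gamma^*(N+\e D)\cdot\ell\geq0$. But $\Sigma_\gamma^*N\cdot\ell=0$, by Lemma~\ref{lem:zero} and \eqref{eq:degenerate}.

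\step3 \emph{Conclusion.}

Suppose that $\eta=(M|_C)^{b-1}$ is positive, and let $H$ be an ample model class on $S$ with $H\cdot\ell=1$. Let $\overline C$ be any effective extension of $C$. On a compactification of $Z$, blow up the intersection of the diagonal with $\pi^*\overline C$. The exceptional divisor $E$ satisfies $0\leq E\leq\pi^*\overline C$. Set $G=\pi^*\overline C-E$.

The degree $v$ of $\widetilde A^e$ on the fibers of $Z$ is positive, since neither projection of $Z$ lies in $\cD_\Gamma$. By Step 1, $G$ contains the strict transform of $\pi^*C$, so $\widetilde A^e\cdot G\cdot\ell\geq v\eta$. On the other hand $\gamma P=\gamma Q$ along $C$, so $\Sigma_\gamma$ lifts and $\Sigma_\gamma^*E$ is an effective extension of $C$. Hence $\Sigma_\gamma^*G\cdot\ell\leq\overline C\cdot\ell-\eta$ for all $\gamma$. Applying Step 2 to $G-\eta'\pi^*H$ for every $\eta'<\eta$, we get $2\eta\leq\overline C\cdot\ell$. This contradicts Lemma~\ref{lem:inf}.
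\end{proof}

\subsection{Varying multipliers}
The \textbf{multipliers} of a fixed point are the eigenvalues of the differential along the fiber.

\begin{pro}\label{pro:multiplier}
Assume that $S$ is normal and that $f$ is good on every fiber. Let $P$ be a section which is fixed by $f$, disjoint from $\cD_\Gamma$, and not $\Gamma$-periodic. Suppose that a multiplier of $P$ is a non-constant regular function $a$. If the family is non-degenerate over a component $C_0$ of a level set of $a$, then it is non-degenerate.
\end{pro}

\begin{proof}
Choose $L$ such that $M=\langle L,L,L\rangle$ satisfies $(M|_{C_0})^{b-1}>0$. If the family is degenerate, then $\langle L',L',L'\rangle^b=0$ for $L'=L+L_1+L_2+L_3$, and \eqref{eq:degenerate} follows.

View $a$ as a morphism to $\P^1$, and set $C_\zeta=\{a=\zeta\}$. Then $M^{b-1}\cdot a^*\cO(1)\geq(M|_{C_0})^{b-1}>0$. For each model class $M_j$ approximating $M$, we have $(M_j|_{C_\zeta})^{b-1}=M_j^{b-1}\cdot a^*\cO(1)$ for all but finitely many $\zeta$. By (I1) the left-hand side converges uniformly in $\zeta$, because the $C_\zeta$ have bounded degree. Hence, if $\zeta$ is a root of unity of large prime order $p$, some component $C$ of $C_\zeta$ satisfies $(M|_C)^{b-1}>0$.

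Near $P$, the schemes $\Fix(f)\subset\Fix(f^p)$ are defined by two equations and have finite fibers, so they are flat over $S$. For large $p$ they coincide at the generic point of $P$, where $1+Df+\dots+Df^{p-1}$ is invertible. They differ along $P(C)$, where their fibers have different tangent spaces. By flatness, $\Fix(f^p)$ has a second component which contains $P(C)$ and dominates $S$. After base change to its normalization we get a periodic section $Q\neq P$, which agrees with $P$ along a divisor above $C$. This contradicts Lemma~\ref{lem:collision}.
\end{proof}

\subsection{Fixed points with constant multipliers}
Let $x\in X_s\setminus D_\Gamma$ be fixed by $\Gamma$, and let $\varrho\colon\Gamma\to\GL(T_xX_s)$ be the tangent representation. The word ``good'' now refers to the fiber $X_s$. We say that $x$ \textbf{persists} if it lies on an irreducible subvariety of $\X$ which dominates $S$ and is fixed pointwise by a finite index subgroup. We say that $x$ \textbf{has constant multipliers} if, for every good $f$, the multipliers of $f$ are constant on each component of $\Fix(f)$ through $x$.

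\begin{pro}\label{pro:neutral}
Assume that $\Gamma^*$ is torsion free. If $x$ has constant multipliers and does not persist, then $\varrho(\Gamma)$ is not virtually solvable, and $x$ is a saddle point of a good element.
\end{pro}

\begin{proof}
Let $\Gamma_0$ be the preimage of the identity component of the Zariski closure of $\varrho(\Gamma)$, and let $\Gamma_1=[\Gamma_0,\Gamma_0]$. This is a non-elementary normal subgroup of $\Gamma$. Its image is unipotent if $\varrho(\Gamma)$ is virtually solvable, and Zariski dense in $\mathsf{SL}_2(\C)$ otherwise.

The locus $\Fix(\Gamma_1)$ is $\Gamma$-invariant, and it has finite fibers outside $\cD_\Gamma$. Since $x$ does not persist, none of its components through $x$ dominates $S$. So there is a holomorphic disk $(\mathbb D,0)\to(S,s)$ such that
\begin{equation}\label{eq:isolated}
x\text{ is an isolated fixed point of }\Gamma_1\text{ in }\X_{\mathbb D}.
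\end{equation}
Let $(z,t)\in\C^2\times\mathbb D$ be local coordinates centered at $x$.

\step1 \emph{The group $\varrho(\Gamma_1)$ is not unipotent.}

Suppose it is. Each $g\in\Gamma_1$ is then the exponential of a formal vertical vector field $V_g$, and the Taylor coefficients of $g^c=\exp(cV_g)$ are polynomials in $c$. The components of $V_g$ and those of $g-\mathrm{id}$ generate the same ideal of $R=\C[[z,t]]$. The $R$-module $\mathcal M$ spanned by all the $V_g$ is invariant under $\Gamma_1$, hence under every $g^c$. Choose generators $V_i=V_{g_i}$, $1\leq i\leq r$. Choose $f\in\Gamma_1$ for which the multiplicity $\mu$ of $x$ as a fixed point in $X_s$ is minimal, hence finite, and set
\[
F_c=g_1^{c_1}\circ\dots\circ g_r^{c_r}\circ f,\qquad c\in\C^r.
\]
The multiplicity equals $\mu$ for $c$ in a Zariski neighborhood of $0$. Over this neighborhood, the formal fixed scheme of $F_c$ is finite and flat of degree $\mu$ over the space of parameters $(c,t)$.

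We claim that $\tr D_zF_c-2$ and $\det D_zF_c-1$ are nilpotent on this scheme. For $c\in\Z^r$ in the neighborhood, their characteristic polynomials modulo $t^k$ depend only on a finite jet of $F_c\in\Gamma_1$. The elements of $\Gamma_1$ with trivial jet form a normal subgroup of $\Gamma$, which is non-elementary because the group of jets is nilpotent. By Lemma~\ref{lem:good}, $F_c$ has the same jet as a good element $h^nF_ch^n$, whose multipliers are constant, equal to $1$. The claim follows, since $\Z^r$ is Zariski dense.

Let $K$ be the fraction field of a component of $\C[[c,z,t]]/(F_c(z,t)-z)$. It is a finite extension of the fraction field of $\C[[c,t]]$, so the derivations $\partial_i=\partial/\partial c_i$ extend to $K$. The matrix $J=D_zF_c-1$ is nilpotent over $K$. Differentiating the fixed point equation gives
\begin{equation}\label{eq:bertini}
J\,\partial_iz=-\widetilde V_i(z),\qquad\widetilde V_i=(g_1^{c_1}\circ\dots\circ g_{i-1}^{c_{i-1}})_*V_i.
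\end{equation}
By Nakayama's lemma, the $\widetilde V_i(z)$ and the $V_i(z)$ span the same subspace $\Lambda\subset K^2$. The kernel $\mathfrak p$ of $R\to K$ does not contain $t$, so $\Lambda\neq0$ by \eqref{eq:isolated}. By \eqref{eq:bertini}, $\Lambda$ is a line, equal to both the image and the kernel of $J$, and some $\partial_iz$ does not belong to $\Lambda$. In particular $z$ is not algebraic over $\C((t))$, so $\mathfrak p$ has height at most $1$. Moreover $\mathfrak p$ contains the $\Gamma_1$-invariant ideal $I$ generated by the $\det(V_i,V_j)$.

If $I=0$, then $\mathcal M=RV_f$, because the two components of $V_f$ are coprime. The curve of fixed points of $f$ is then fixed by $\Gamma_1$, contradicting \eqref{eq:isolated}. If $I\neq0$, then $\mathfrak p=(\varphi)$ is a minimal prime over $I$. It is invariant under a finite index subgroup, hence under every $V_g$. Over $K$, the form $d_z\varphi$ therefore kills $\Lambda$ as well as the $\partial_iz$, so it vanishes. This means that $\mathfrak p$ is stable under $\partial/\partial z_1$ and $\partial/\partial z_2$, which forces $\mathfrak p=(t)$, a contradiction.

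\step2 \emph{If no good element is a saddle at $x$, then $\varrho(\Gamma_1)$ is conjugate into $\mathsf{SU}_2$.}

Let $h\in\Gamma_1$ be good and $\gamma\in\Gamma_1$. By Lemma~\ref{lem:good}, $\tr\varrho(h^{2n}\gamma)\in[-2,2]$ for large $n$. The eigenvalues of $\varrho(h)$ have modulus $1$, so this bounded sequence is recurrent, and $\tr\varrho(\gamma)\in[-2,2]$. An irreducible group with bounded traces is bounded.

\step3 \emph{The group $\varrho(\Gamma_1)$ is not contained in $\mathsf{SU}_2$.}

Suppose it is. If $g\in\Gamma_1$ is good and $\varrho(g)\neq1$, its multipliers are constants different from $1$ on the component of $\Fix(g)$ through $x$. This component is therefore finite and \'etale over $S$, and it gives a section $x_g\colon\mathbb D\to\X_{\mathbb D}$ through $x$. By Lemma~\ref{lem:good} there is such an element $h$. We show that every $\gamma\in\Gamma_1$ fixes $x_h$, contradicting \eqref{eq:isolated}.

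Take $n$ large with $\varrho(h^n)\neq1$, and let $G$ be the semigroup generated by $g_1=h^n$ and $g_2=h^n\gamma h^n$. By \eqref{eq:pingpong}, the maps $(g_i^{\pm1})^*$ preserve a narrow cone around $\theta_{h^{\pm1}}$ in $\Pi_\Gamma$, on which they multiply norms by at least $2$. So every $g\in G$ is good, and we may scale $\theta_{g^{\pm1}}$ to be close to $\theta_{h^{\pm1}}$. Summing \eqref{eq:cocycle} along the word $g$ gives a geometric series, whence $|\phi_{g,\theta_g}|\leq c\lambda_g$ above a slightly smaller disk, and likewise for $g^{-1}$. Hence the potentials of $\widehat T_{g^{\pm1}}$ relative to $\Theta(\theta_{g^{\pm1}})$ are bounded independently of $g$. Since $u_h-E_h$ is relatively ample near $t=0$, we get, after shrinking $\mathbb D$,
\[
\widehat T_g+\widehat T_{g^{-1}}=\omega_g+[E_h]-dd^c\psi_g.
\]
Here the smooth forms $\omega_g$ dominate a fixed K\"ahler form, and $\sup\psi_g-\psi_g(x)\leq c$ for all $g\in G$.

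Let $g\in G$ satisfy $\varrho(g)\neq1$. Since $x_g$ is fixed by $g$, we have $x_g^*\widehat T_{g^{\pm1}}=0$. By Jensen's formula, the area of $x_g$ on $\{|t|<r\}$ is at most $c/|\log r|$ for small $r$. Holomorphic disks of small area have bounded derivatives on smaller disks. So each Taylor coefficient of $x_g$ at $0$ is bounded independently of $g$.

Choose the coordinates so that $x_h=\{z=0\}$, and suppose that $g_2(0,t)=(t^kw+O(t^{k+1}),t)$ with $w\neq0$. Then $G$ acts on the jets $z=t^k\zeta$ by Euclidean isometries $\zeta\mapsto\varrho(g)\zeta+w_g$. If $\varrho(g)\neq1$, the $k$-th coefficient of $x_g$ is $(1-\varrho(g))^{-1}w_g$, so $w_g$ is bounded. If $\varrho(g)=1$, use $w_g=w_{gg_1}$. Thus $G$ has a bounded orbit, hence a fixed point. This point must be $0$, the only fixed point of $g_1$. So $w=0$, a contradiction. Therefore $g_2$ fixes $x_h$, and so does $\gamma$.
\end{proof}

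\subsection{Saddle points}

\begin{pro}\label{pro:saddle}
Theorem~\ref{thm:anchor} holds if each $x_i$ is a saddle point of a good element, and $\Gamma$ preserves no line in $T_{x_i}X_s$.
\end{pro}

\begin{proof}
\step1 \emph{Rescaling at one saddle.}

Let $x_i$ be a saddle point of a good element $f$, with unstable multiplier $a$. Choose local coordinates $(z,y,t)$ on $\X$, with $t\in S$, such that $\{z=0\}$ and $\{y=0\}$ are the unions of the local stable and unstable manifolds of the continuation of $x_i$. We also require $f$ to be linear on the unstable manifold in $X_s$. Then
\[
z\circ f=az\big(1+O(|y|+\mathrm{dist}(t,s))\big),\qquad|y\circ f|\leq|y|.
\]
Let $\xi\colon\C\to X_s$ be the linearizing parametrization of the unstable manifold, and write $\xi^*T_f=dd^cw$. By invariance $\xi^*T_{f^{-1}}=0$, so the continuous subharmonic function $w$ is not harmonic (Lemma~\ref{lem:entire}).

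Fix $r>0$ and $\kappa<1$. On the set where $|a^nz|<r$ and $\mathrm{dist}(\cdot,x_i)<\kappa^n$, the estimates above give $f^{n-k}=\xi(a^{n-k}z)+o(1)$, for a fixed $k$ depending on $r$. So, on this set,
\begin{equation}\label{eq:rescale}
\lambda_f^n\widehat T_f\ \text{ has a potential of the form }\ w(a^nz)+o(1).
\end{equation}

\step2 \emph{A non-zero Monge--Amp\`ere measure.}

The intersection of the images of the germ $\{z=0\}$ under $\Gamma$ is a $\Gamma$-invariant germ $Z_i$. It meets $X_s$ only at $x_i$, since the stable direction is not invariant. So it is finite over $S$, and a finite index subgroup fixes it pointwise. By hypothesis, the fibered product of the $Z_i$ is reduced to $x$. By Noetherianity we get finitely many functions $z_j$ on $W=\X^m_S$, whose only common zero near $x$ is $x$. Each of them comes from Step 1, with data $f_j,a_j,w_j$ on a factor $i(j)$.

The map $\Psi=(z_j)$ is finite near $x$. Choose $\e\to0$ and integers $n_j$ such that $a_j^{n_j}\e\to c_j\neq0$. By the {\L}ojasiewicz inequality, the diameter of $\{\|\Psi\|<r\e\}$ is bounded by a positive power of $\e$. So \eqref{eq:rescale} applies, and on this set $T_\e=\sum_j\lambda_{f_j}^{n_j}p_{i(j)}^*\widehat T_{f_j}$ has a potential $\widetilde w(\Psi/\e)+o(1)$, where $\widetilde w(\zeta)=\sum_jw_j(c_j\zeta_j)$.

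The cycles $(\Psi/\e)_*[W]$ converge to the tangent cone $\mathcal C$ of $\Psi_*[W]$, which has dimension $n=2m+b$. Integration by parts and the Chern--Levine--Nirenberg inequality then give, for every test function $\chi$,
\[
\int_W\chi(\Psi/\e)\,T_\e^n\longrightarrow\int_{\mathcal C}\chi\,(dd^c\widetilde w)^n.
\]
Some coordinate projection $\mathcal C\to\C^n$ is dominant, and a product of $n$ of the atomless measures $dd^cw_j$ gives no mass to hypersurfaces. So the limit is positive for a suitable $\chi$.

\step3 \emph{Conclusion.}

Let $L=\sum_j(L_{f_j}+L_{f_j^{-1}})$ and $\widetilde L=\sum_ip_i^*L$. For the model classes approximating $\widetilde L$, the top self-intersection is the integral of the top power of the curvature. Mass is lower semi-continuous, so Step 2 gives $\widetilde L^n>0$. Let $H$ be an ample model class on $S$. By Siu's inequality and (I1), there is $c>0$ such that $\widetilde L-c\pi^*H$ has non-negative intersection with all products of nef classes. Set $M=\langle L,L,L\rangle$ and $v=L^2\cdot X_s>0$. Intersecting with $\prod_ip_i^*L^2\cdot\pi^*(M^kH^{b-1-k})$ gives
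\[
m\,M^{k+1}\cdot H^{b-1-k}\geq cv\,M^k\cdot H^{b-k}\qquad(0\leq k<b).
\]
Hence $M^b>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:anchor}}
We argue by induction on $b$, the case $b=0$ being trivial. The hypothesis is preserved by quasi-finite base changes and by passing to finite index subgroups. So we assume $S$ normal and $\Gamma^*$ torsion free.

If $x_i$ persists, the subvariety along which it does so is finite and surjective over the germ $(S,s)$, which is irreducible. Removing the persistent points from the list therefore leaves $x$ isolated. So we assume that no $x_i$ persists; the list is not empty, since $b\geq1$.

If every $x_i$ has constant multipliers, we conclude by Propositions~\ref{pro:neutral} and~\ref{pro:saddle}. Otherwise a good element $f$ has a non-constant multiplier on a component of $\Fix(f)$ through some $x_i$. We make a finite normal base change and shrink the base around $s$, so that this component gives a section $P$ disjoint from $\cD_\Gamma$, the multiplier is a regular function $a$, and $f$ is good on every fiber. The section $P$ is not $\Gamma$-periodic, because $x_i$ does not persist. By induction, the family is non-degenerate over a component of $\{a=a(s)\}$ through $s$. Proposition~\ref{pro:multiplier} finishes the proof.\qed

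\section{Unlikely intersections in families}\label{sec:heights}

We now consider a family over a number field $\mathbf k\subset\C$, with $\Gamma$ generated by two loxodromic elements $f$ and $g$. The \textbf{level} of $s\in S(\C)$ is the least degree of a curve in $X_s$ containing all common periodic points of $f$ and $g$, and is infinite if there is no such curve.

\subsection{Heights of fibers}\label{par:heights}
Assume that the family is prepared, that (P2) also holds for $D_f$ and $D_g$, and that $S$ is smooth and closed in $\mathbb A^r$. Let $h$ denote the Weil height. We use reading (c) of \S\ref{par:canonical}, and let $\mathcal V$ be the space spanned by the $\gamma^*A_i$ and the canonical classes.

For $s\in S(\Qbar)$, let $[B_1,B_2,B_3]_s$ be the normalized arithmetic intersection number on $X_s$; it is $\Gamma$-invariant. If the $B_i$ are of the form $\gamma^*A_j$, it is non-negative, and it is a Weil height for $\langle B_1,B_2,B_3\rangle$ as a function of $s$ \cite{Zhang}. For $B=\Theta(u)+\varphi$, let $\|B\|$ be $\|u\|$ plus the least constant $c$ such that $|\varphi|\leq c\,\pi^*\beta$. Changing the metrics one at a time, we get
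\begin{equation}\label{eq:continuity}
\big|[B_1,B_2,B_3]_s\big|\leq c\,\|B_1\|\,\|B_2\|\,\|B_3\|\,(1+h(s))
\end{equation}
whenever $B_2$ and $B_3$ are semipositive. In particular the intersection numbers extend to $\mathcal V$ by continuity.

The next lemma is a crude but uniform version of Zhang's inequality on the essential minimum; compare \cite{DP}.

\begin{lem}\label{lem:chow}
Let $Y\subset\P^n_{\Qbar}$ be an irreducible surface of degree $\delta$. If its points of height at most $\eta$ lie on no curve of degree at most $6\delta^2$, then $\overline{\cO(1)}^3\cdot Y\leq c(n)\,\delta\,(1+\eta)$.
\end{lem}

\begin{proof}
Let $\Phi$ be the Chow form of $Y$, an irreducible form of degree $3\delta$ in three linear forms. Let $\mathcal E$ be the space of its multiples of degree $6\delta$. A form $G$ of degree $6\delta$ belongs to $\mathcal E$ if and only if $G(\sigma_0y,\sigma_1y,\sigma_2y)=0$ for all $y\in Y$ and all skew-symmetric matrices $\sigma_i$. The coefficients of this polynomial in the $\sigma_i$ are forms of degree $6\delta$ in $y$, so it is enough to test the points of height at most $\eta$. Thus $\mathcal E$ is defined by linear equations of height at most $c\delta(1+\eta)$. Its codimension is at most $2^{3(n+1)}\dim\mathcal E$.

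The absolute Siegel lemma \cite[Lemme 4.7]{DP} gives a non-zero $G\in\mathcal E$ with
\[
h(G)\leq h(\mathcal E)/\dim\mathcal E+\log\dim\mathcal E+1\leq c\delta(1+\eta).
\]
By Gelfond's inequality, $h(\Phi)\leq h(G)+c\delta$. Finally $h(\Phi)$ and $\overline{\cO(1)}^3\cdot Y$ differ by at most $c\delta$ \cite[\S4.3]{BGS}.
\end{proof}

\begin{pro}\label{pro:arith}
Let $(s_k)$ be a sequence in $S(\Qbar)$ whose levels tend to infinity.
\begin{enumerate}[\rm(1)]
\item For all canonical classes, $[L_1,L_2,L_3]_{s_k}=o(1+h(s_k))$.
\item If $h(s_k)$ is bounded, then some fiber of the family is a Kummer group.
\end{enumerate}
\end{pro}

\begin{proof}
Let $[\cdot,\cdot,\cdot]$ be the limit of $[\cdot,\cdot,\cdot]_{s_k}/(1+h(s_k))$ along an arbitrary non-principal ultrafilter. It is a symmetric, $\Gamma$-invariant trilinear form on $\mathcal V$. For loxodromic $\gamma$ and $B\in\mathcal V$, we have $[L_\gamma,L_\gamma,B]=\lambda_\gamma^{-2n}[L_\gamma,L_\gamma,\gamma^{n*}B]$ and $\|\gamma^{n*}B\|=O(\lambda_\gamma^n)$. By \eqref{eq:continuity},
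\begin{equation}\label{eq:square}
[L_\gamma,L_\gamma,\cdot\,]=0.
\end{equation}

\step1 \emph{All triple products of the four classes $L_{f^{\pm1}}$, $L_{g^{\pm1}}$ vanish.}

The heights attached to $L_{f^{\pm1}}$ vanish at $f$-periodic points, and $u_f-E_f$ is relatively ample. So the $f$-periodic points of $X_s\setminus D_f$ have $A_1$-height at most $c(1+h(s))$. The same holds for $g$. Given a large number $R$, choose $n$ and $n'$ such that $\lambda_f^n$ and $\lambda_g^{n'}$ are comparable to $R$, and set
\[
B=f^{n*}A_1+(f^{-n})^*A_1+g^{n'*}A_1+(g^{-n'})^*A_1.
\]
This is the pull-back of $\overline{\cO(1)}$ by a Segre map to a projective space which does not depend on $R$. The image of $X_s$ has degree $O(R^2)$. The common periodic points outside $D_f\cup D_g$ are mapped to points of height at most $4c(1+h(s))$. For fixed $R$ and large $k$, Lemma~\ref{lem:chow} applies to $X_{s_k}$, whence $[B,B,B]\leq c'R^2$. All terms in the expansion of $[B,B,B]$ are non-negative. We divide by $R^3$ and let $R\to\infty$.

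\step2 \emph{There is a linear form $\Lambda$ on $\mathcal V$, vanishing on canonical classes, such that
\begin{equation}\label{eq:hodge}
[L_1,L_2,\cdot\,]=(\theta_1\cdot\theta_2)\,\Lambda
\end{equation}
for all canonical classes $L_1,L_2$, where $\theta_i\in V$ is the class of $L_i$.}

The arithmetic Hodge index theorem \cite{YZ1} says that $[D,D,N]_s\leq0$ when $N$ is arithmetically nef, ample on $X_s$, and orthogonal to $D$ on $X_s$. By approximation, $[D,D,L_3]\leq0$ whenever $L_3$ is canonical and the class of $D$ is orthogonal to $\theta_3$.

If $\R\theta_1\neq\R\theta_3$, set $\Lambda(L_1,L_3)=[L_1,L_3,\cdot\,]/(\theta_1\cdot\theta_3)$. Suppose that also $\R\theta_2\neq\R\theta_3$ and $[L_1,L_2,L_3]=0$. The element $D=L_1/(\theta_1\cdot\theta_3)-L_2/(\theta_2\cdot\theta_3)$ is orthogonal to $\theta_3$, and $[D,D,L_3]=[D,L_1,L_3]=0$ by \eqref{eq:square}. The Cauchy--Schwarz inequality gives $[D,\cdot\,,L_3]=0$. So, whenever both forms are defined,
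\[
[L_1,L_2,L_3]=0\ \Longrightarrow\ \Lambda(L_1,L_3)=\Lambda(L_2,L_3).
\]
By Step 1, $\Lambda:=\Lambda(L_f,L_{f^{-1}})=\Lambda(L_g,L_{f^{-1}})=\Lambda(L_g,L_{g^{-1}})$. This form is invariant under $f$ and under $g$, hence under $\Gamma$. So it vanishes on every $L_\gamma$, an eigenvector with eigenvalue $\lambda_\gamma\neq1$. The implication now shows that the equality $\Lambda(L_1,L_3)=\Lambda$ is preserved when one of the two classes is changed. This proves \eqref{eq:hodge} when $\R\theta_1\neq\R\theta_2$. Otherwise the two automorphisms share an iterate, $L_1$ and $L_2$ are proportional, and \eqref{eq:hodge} is \eqref{eq:square}. Assertion (1) follows.

\step3 \emph{Proof of (2).}

Choose canonical classes $L_i$ whose classes form a basis of $\Pi_\Gamma$. For each $i$ and each $\gamma\in\{f,g\}$, some combination $D=\gamma^*L_i-\sum c_jL_j$ has trivial class in $V$. It is the trivial bundle, with metrics given by continuous functions $\varphi_v$. By \eqref{eq:hodge}, $[D,D,A_1]=0$.

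The number $-[D,D,A_1]_s$ is a sum of local terms, which are non-negative by the local Hodge index theorem \cite[\S2]{YZ1}. Up to a fixed constant, the place $\mathbf k\subset\C$ contributes the average, over the $\mathbf k$-conjugates $s'$ of $s$, of the Dirichlet integral
\[
\int_{X_{s'}}d\varphi_\infty\wedge d^c\varphi_\infty\wedge c_1(A_1).
\]
Let $\mathcal E(s')$ be the sum of these integrals over our finitely many combinations $D$. Since $\varphi_\infty$ is continuous on $\X(\C)$, the function $\mathcal E$ is lower semi-continuous. Since $h(s_k)$ is bounded, its average over the conjugates of $s_k$ tends to $0$, and at least half of these conjugates lie in a fixed compact subset of $S(\C)$. Hence $\mathcal E(s)=0$ for some $s\in S(\C)$.

On this fiber the functions $\varphi_\infty$ are constant. So the curvatures of the $L_i$ span a $\Gamma$-invariant space of currents, and Theorem~\ref{thm:criterion} applies.
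\end{proof}

\subsection{Proof of Theorem~\ref{B}}
By \S\ref{par:prelim}, we may assume that $q(X)=0$ and that $\langle f,g\rangle$ is non-elementary. By the Hodge index theorem $H^2\leq d$, so $X$ embeds in $\P^{d+1}$ with degree at most $d$, and the graphs of $f$ and $g$ have degree at most $4d$. Using Chow varieties, we see that all such triples $(X,f,g)$ are complex fibers of finitely many families defined over $\Qbar$.

\step1 \emph{A minimal counterexample.}

Suppose that, in some family over $\Qbar$, the fibers which are not Kummer groups have unbounded level. Choose one for which $b$ is minimal. By minimality, this property survives the base change of \S\ref{par:families}. So we are in the setting of \S\ref{par:heights}, \emph{no} fiber is a Kummer group, and the level is bounded on every proper closed subset of $S$ defined over $\Qbar$.

\step2 \emph{Choice of the parameters.}

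For each $k$ there is a finite tuple of common periodic points, in some $X_s\setminus(D_f\cup D_g)$, which lies on no curve of degree at most $k$. Let $m_k$ be its length. The tuples which avoid $\cD_f\cup\cD_g$ and lie on no such curve form an open subset $O_k\subset\X^{m_k}_S$. Among the irreducible subvarieties of $O_k$ which are fixed pointwise by $f^n$ and $g^n$ for some $n\geq1$, choose one of maximal dimension, $Z_k$. It is defined over $\Qbar$, and it is quasi-finite over $S$.

So there is a coordinate projection $p\colon S\to\mathbb A^e$, with $e=\dim Z_k$, which is dominant on $Z_k$. After extraction, $e$ and $p$ do not depend on $k$. Choose $s_k\in\pi(Z_k)(\Qbar)$ such that the coordinates of $p(s_k)$ are roots of unity. The level of $s_k$ exceeds $k$. By Step 1, $(s_k)$ eventually leaves every proper closed subset defined over $\Qbar$.

\step3 \emph{The heights $h(s_k)$ are bounded.}

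Fix one index $k$, and a complex point $x\in Z_k$ which is generic over $\Qbar$. Let $Y$ be a component through $\pi(x)$ of the fiber of $p$; it has dimension $b-e$. The point $x$ is fixed by some non-elementary group $\Gamma'=\langle f^n,g^n\rangle$. Every finite index subgroup of $\Gamma'$ contains powers of $f$ and $g$. By genericity and maximality, its fixed locus is contained in $Z_k$ near $x$. Since $p$ is generically finite on $Z_k$, the point $x$ is an isolated fixed point of this subgroup in $\X^{m_k}_Y$.

Theorem~\ref{thm:anchor} gives a sum $L$ of canonical classes such that $M=\langle L,L,L\rangle$ satisfies $(M|_Y)^{b-e}>0$. Hence
\[
(M+p^*\cO(1))^b\geq M^{b-e}\cdot(p^*\cO(1))^e\geq(M|_Y)^{b-e}>0.
\]
Let $L_{(j)}$ be the approximations of $L$ from \S\ref{par:canonical}, and let $H_S$ be the hyperplane class of $S\subset\P^r$. By Siu's inequality there is $c>0$ such that $\langle L_{(j)},L_{(j)},L_{(j)}\rangle+p^*\cO(1)-2cH_S$ is big for all large $j$. The height attached to a big class is bounded from below on a dense open set. Fixing a large $j$ and using \eqref{eq:continuity}, we get
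\[
[L,L,L]_s+h(p(s))\geq c\,h(s)-c'
\]
on a dense open subset of $S$. This applies to $s_k$ for large $k$. As $h(p(s_k))=0$, Proposition~\ref{pro:arith}(1) shows that $h(s_k)$ is bounded.

By Proposition~\ref{pro:arith}(2), some fiber is a Kummer group. This contradicts Step 1.\qed

\section{Around Theorem~\ref{B}: consequences and comments}\label{sec:end}

\subsection{Proof of Theorem~\ref{A}}
Here $q(X)=0$, and the surfaces form a bounded family, as above. Their automorphisms of degree at most $d$ form a scheme of finite type with finite fibers, so their number is bounded. Thus the pairs $(X,\Gamma)$ are fibers of finitely many families. By Noetherian induction, it suffices to treat a dense open subset of the base of each of them.

Choose $f\in\Gamma$ good on the generic fiber, hence on every fiber after shrinking the base. Choose a loxodromic $g\in\Gamma$ such that $\langle f,g\rangle$ is non-elementary. Then $D_{\langle f,g\rangle}=D_\Gamma$, so by Lemma~\ref{lem:top} the group $\langle f,g\rangle$ is a Kummer group on the same fibers as $\Gamma$. On the other fibers, Theorem~\ref{B} puts the $\Gamma$-periodic points on a curve of bounded degree.

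Let $\mathcal H\to S$ be the Chow variety of the curves of at most that degree, and $\mathcal C\subset\X\times_S\mathcal H$ the universal curve. The set $\bigcap_{\gamma\in\Gamma}\gamma(\mathcal C)$ is Zariski closed, so its fibers over $\mathcal H$ have a bounded number of irreducible components. These fibers are $\Gamma$-invariant, so their one-dimensional components lie in $D_\Gamma$. If $(X_s,\Gamma)$ is not a Kummer group, one of them contains all its periodic points. The theorem follows.\qed

\subsection{Proof of Corollary~\ref{Cor}}
We may assume that $q=0$. By \S\ref{par:families}, we may also assume that the family is prepared, and that either all fibers are Kummer groups or none is. In the second case, Theorem~\ref{A} bounds the size of the finite orbits outside $\cD_\Gamma$ by some $N$. These orbits are then fixed pointwise by the intersection of all subgroups of index at most $N$, which has finite index. Its fixed locus is a proper closed subset of $\X$, so the periodic points are not Zariski dense.\qed

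\subsection{Open problems}
Our proof uses compactness and Noetherian induction, and gives no explicit value for $N(d)$; the effective form of the question in \cite[\S6.3]{CD} is not settled here. In case (3) of Theorem~\ref{B}, we do not bound the number of common periodic points on the curve. Finally, Theorem~\ref{thm:anchor} needs an actual fixed point, so it does not give a uniform statement for points of small canonical height.

\begin{thebibliography}{99}

\bibitem{AZ} M.~Abboud and Y.~Zhang, \emph{Uniform bound on common periodic points for families of regular plane polynomial automorphisms}, arXiv:2602.10310.

\bibitem{BLS} E.~Bedford, M.~Lyubich and J.~Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. IV: The measure of maximal entropy and laminar currents}, Invent. Math. 112 (1993).

\bibitem{Blanc} J.~Blanc, \emph{On the inertia group of elliptic curves in the Cremona group of the plane}, Michigan Math. J. 56 (2008).

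\bibitem{BGS} J.-B.~Bost, H.~Gillet and C.~Soul\'e, \emph{Heights of projective varieties and positive Green forms}, J. Amer. Math. Soc. 7 (1994).

\bibitem{BE} X.~Buff and A.~Epstein, \emph{Bifurcation measure and postcritically finite rational maps}, in Complex dynamics: families and friends, A K Peters, 2009.

\bibitem{CS} G.~Call and J.~Silverman, \emph{Canonical heights on varieties with morphisms}, Compositio Math. 89 (1993).

\bibitem{Cantat} S.~Cantat, \emph{Dynamics of automorphisms of compact complex surfaces}, in Frontiers in complex dynamics, Princeton Univ. Press, 2014.

\bibitem{CD} S.~Cantat and R.~Dujardin, \emph{Finite orbits for large groups of automorphisms of projective surfaces}, arXiv:2012.01762. References are to the version of December 2020.

\bibitem{CDp} S.~Cantat and C.~Dupont, \emph{Automorphisms of surfaces: Kummer rigidity and measure of maximal entropy}, J. Eur. Math. Soc. 22 (2020).

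\bibitem{CTZ} P.~Corvaja, J.~Tsimerman and U.~Zannier, \emph{Finite orbits in surfaces with a double elliptic fibration and torsion values of sections}, arXiv:2302.00859.

\bibitem{DP} S.~David and P.~Philippon, \emph{Minorations des hauteurs normalis\'ees des sous-vari\'et\'es des tores}, Ann. Scuola Norm. Sup. Pisa 28 (1999).

\bibitem{DKY} L.~DeMarco, H.~Krieger and H.~Ye, \emph{Common preperiodic points for quadratic polynomials}, J. Mod. Dyn. 18 (2022).

\bibitem{DM} L.~DeMarco and N.~M.~Mavraki, \emph{Dynamical relations on $\P^1$, higher bifurcations, and arithmetic bigness}, arXiv:2610.40147.

\bibitem{DGH} V.~Dimitrov, Z.~Gao and P.~Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. 194 (2021).

\bibitem{DT} P.~Dolce and F.~Tropeano, \emph{Isogeny rigidity under algebraic group actions and finite translation orbits}, with an appendix by E.~Amerik, arXiv:2611.03606.

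\bibitem{DF} R.~Dujardin and C.~Favre, \emph{The dynamical Manin--Mumford problem for plane polynomial automorphisms}, J. Eur. Math. Soc. 19 (2017).

\bibitem{FLST} E.~Fuchs, M.~Litman, J.~Silverman and A.~Tran, \emph{Orbits on K3 surfaces of Markoff type}, arXiv:2201.12588.

\bibitem{GY} C.~Gong and J.~W.~Yap, \emph{Non-archimedean rigidity and uniformity for common preperiodic points}, arXiv:2607.19252.

\bibitem{JY} Z.~Ji and J.~W.~Yap, \emph{Non-archimedean rigidity and the uniform dynamical Manin--Mumford for $(\P^1)^n$}, arXiv:2610.40152.

\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{MS} N.~M.~Mavraki and H.~Schmidt, \emph{On the dynamical Bogomolov conjecture for families of split rational maps}, Duke Math. J. 174 (2025).

\bibitem{Roda} M.~Roda, \emph{Classifying hyperbolic ergodic stationary measures on compact complex surfaces with large automorphism groups}, arXiv:2410.18350.

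\bibitem{Sei} A.~Seidenberg, \emph{Derivations and integral closure}, Pacific J. Math. 16 (1966).

\bibitem{YZ1} X.~Yuan and S.-W.~Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. 367 (2017).

\bibitem{YZ2} X.~Yuan and S.-W.~Zhang, \emph{Adelic line bundles on quasi-projective varieties}, Ann. of Math. Studies, Princeton Univ. Press, 2026.

\bibitem{Zhang} S.-W.~Zhang, \emph{Heights and reductions of semi-stable varieties}, Compositio Math. 104 (1996).

\end{thebibliography}

\end{document}
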